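\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{flatthm}{Flat Theorem}
\newtheorem*{restated}{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ran}{\mathcal{R}}
\newcommand{\GF}{\mathbf{GF}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\unit}[1]{\langle #1\rangle}

\title{Cancellation Will Not Save You: Polynomial Lower Bounds for Linear Range Searching Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brody and Larsen conjectured that maintaining the parity of the number of points in a query simplex requires polynomial update time or polynomial query time. They singled out the case of \emph{linear} data structures, where the conjecture is a lower bound for depth-2 circuits. We derive this case from the recent flat theorem on the asymptotic spectrum of tensors, which is the only result we import.

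Our bounds hold over every field, with unrestricted coefficients, and already in the plane. For an explicit set of $n$ points and $\Theta(n)$ halfplanes, the update and query times satisfy $t_ut_q=\Omega(n^{0.138})$. In $\Real^d$, update time $n^{o(1)}$ forces query time $n^{1-2/(d+1)-o(1)}$. This is close to the $O(n^{1-1/d})$ query time of partition trees, and the exponent is optimal for line queries in the plane.

Polynomial bounds remain true when either the query algorithm or the update algorithm is an arbitrary cell probe algorithm. They also hold for linear circuits of every constant depth. The conjecture for completely unrestricted data structures remains open.
\end{abstract}

\section{Introduction}
Simplex range searching is a standard example of a problem that appears to need polynomial time per operation. Polynomial lower bounds have long been known for data structures that only add weights, and they extend to data structures that subtract with small coefficients. These proofs rely on positivity or on the size of real numbers. Neither is available if we only want the parity of the number of points in a range.

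Brody and Larsen~\cite{BL} asked for a polynomial lower bound in this setting. Their Conjecture~1 states that for some $n$ points and $\Theta(n)$ simplices in $\Real^d$, supporting weight flips and parity queries requires $t_ut_q=\Omega(n^{\eps})$, where $t_u$ and $t_q$ are the average update and query times. They observed that its restriction to linear data structures gives an $\Omega(n^{1+\delta})$ wire bound for depth-2 linear circuits, and they suggested points and lines in the plane as a hard instance. We show that such an instance is indeed hard.

\subsection{Linear Data Structures}
Fix a field $\F$, a set $P$ of $n$ points and a set $\Ran$ of ranges. Every point has a weight in $\F$. An update adds a value to one weight, and a query asks for the total weight in one range. Let $M\in\{0,1\}^{\Ran\times P}$ be the incidence matrix.

In a \emph{linear data structure}, every cell stores a fixed linear form in the weights. An update probes the cells whose forms involve the updated weight, and a query returns a fixed linear combination of cells. Equivalently, a linear data structure is a decomposition
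\begin{equation}\label{eq:dec}
M=\sum_i U_iV_i^{T},\qquad U_i\in\F^{\Ran},\quad V_i\in\F^{P},
\end{equation}
with one term for each cell. Write $|U|$ for the number of non-zero entries of a vector $U$. The data structure has average query time at most $t_q$ and average update time at most $t_u$ if
\[
\sum_i|U_i|\le|\Ran|\,t_q\qquad\text{and}\qquad\sum_i|V_i|\le n\,t_u .
\]
We always take $t_u,t_q\ge1$. Space and preprocessing are free. For $\F=\GF(2)$ this is the model of~\cite{BL}. For $\F=\mathbb{Q}$ it contains the oblivious group model with arbitrary integer coefficients.

\subsection{Previous Lower Bound Techniques}
\paragraph{The Cell Probe Model.}
For unrestricted dynamic data structures, the highest known bound for an explicit problem is $\Omega((\lg n/\lg\lg n)^2)$. It is due to Larsen~\cite{Larsen12}, and Ko~\cite{Ko} recently reached it for Boolean queries. The polynomial bounds for restricted data structures in~\cite{BL} and in Ko and Weinstein~\cite{KW} use a large input that arrives in a preprocessing phase. They do not apply to a fixed matrix $M$.

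\paragraph{Range Searching.}
Partition trees~\cite{Matousek,Chan} are linear data structures for simplex queries with $t_u=O(\lg n)$ and $t_q=O(n^{1-1/d})$. Fredman~\cite{Fredman} and Chazelle~\cite{Chazelle} proved polynomial lower bounds in the semigroup model. Larsen~\cite{Larsen14} used discrepancy to prove $t_ut_q=\tilde\Omega(n^{1-1/d})$ for halfspace queries in the oblivious group model with bounded coefficients. Over $\GF(2)$, we know of no earlier super-polylogarithmic bound for range searching in a fixed dimension.

\paragraph{Linear Circuits.}
Until this year, the best wire bounds for explicit matrices in depth 2 were $n\lg^{O(1)}n$~\cite{RT,Gal}. This changed with the flat theorem of OpenAI~\cite{Flat} and a companion paper~\cite{Companion}. They imply that the $N\times N$ character table of an abelian group needs $N^{(1+\sqrt2)/2}$ wires in depth 2, and $N^{1+\Omega(1/D^2)}$ wires in constant depth $D$. Tomar~\cite{Tomar} gives proofs and the history of these consequences, and extends them to Kronecker powers. Ye~\cite{Ye} gives versions that weigh the two layers of a depth-2 circuit differently.

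\subsection{The Flat Theorem}\label{sec:flat}
Let $[q]=\{0,\dots,q-1\}$. Given a finite set $W$ of \emph{parties}, a \emph{$W$-tensor} is an element of a tensor product of finite-dimensional $\F$-vector spaces, one for each party. We write $\ket{i}$ for a basis vector. We write $S\le T$ if $S$ is obtained from $T$ by applying a linear map at each party. The direct sum $S\oplus T$ and the product $S\otimes T$ are formed party by party.

A tensor on a subset $A\subseteq W$ is viewed as a $W$-tensor by giving the other parties one-dimensional spaces. The \emph{unit tensor} on $A$ is $\unit{q}_A=\sum_{i\in[q]}\bigotimes_{v\in A}\ket{i}$. When $|A|=2$ we call it a \emph{link}.

A \emph{spectral point}~\cite{Strassen88} is a function $\Phi$ from $W$-tensors to non-negative reals such that $\Phi(\unit{1}_W)=1$ and
\[
S\le T\Rightarrow\Phi(S)\le\Phi(T),\qquad
\Phi(S\oplus T)=\Phi(S)+\Phi(T),\qquad
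\Phi(S\otimes T)=\Phi(S)\Phi(T).
\]
Since $S+T\le S\oplus T$, a spectral point is subadditive under ordinary sums.

For a finite set $A\subset\Real^2$, let $\mu(A)$ be half the perimeter of its convex hull. In particular, $\mu(\{u,v\})$ is the distance from $u$ to $v$.

\begin{flatthm}[\cite{Flat}, planar case]
Let $\F$ be algebraically closed and let $W\subset\Real^2$ be finite with $|W|\ge2$. There is a spectral point $\Phi$ on $W$-tensors over $\F$ such that $\Phi(\unit{q}_A)=q^{\mu(A)/\mu(W)}$ for all $q\ge1$ and all non-empty $A\subseteq W$.
\end{flatthm}

This statement combines the existence of a two-dimensional flat with the mean-width law of~\cite{Flat}; see~\cite[Section~2.2]{Tomar} for an account. The source is a recent preprint, and Tomar accordingly lists the existence of the flat as a hypothesis. We do not reprove it, and \emph{all lower bounds in this paper depend on it}.

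\subsection{Our Results}
All our bounds are for the following explicit instance. The dimension $d\ge2$ is fixed, and hidden constants depend only on $d$.

\paragraph{Grid Problem.}
Let $k\ge3$ and $m=dk^2$. The points are the pairs $(x,y)\in[k]^{d-1}\times[2m]$. The ranges are either
\begin{itemize}
\item the hyperplanes $y=a\cdot x+b$, for $a\in[k]^{d-1}$ and $b\in[m]$, or
\item the halfspaces $y\le a\cdot x+b-\tfrac12$, for $a\in[k]^{d-1}$ and $b\in[m+1]$.
\end{itemize}
There are $n=2dk^{d+1}$ points and between $n/2$ and $n$ ranges. Each hyperplane contains
\[
\Delta=k^{d-1}=\Theta\big(n^{1-2/(d+1)}\big)
\]
points. Our results hold for both choices of ranges. They also hold for simplices, since each halfspace can be replaced by a large simplex that contains the same points.

\begin{theorem}\label{thm:ds}
Every linear data structure for the grid problem, over any field, has
\[
t_ut_q=\Omega\big(\Delta^{\sqrt2-1}\big)
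\qquad\text{and}\qquad
t_q\ge\Delta\cdot2^{-\sqrt{8\lg\Delta\,\lg(\kappa t_u)}},
\]
where $\kappa=6\cdot4^d$. The second bound also holds with $t_u$ and $t_q$ exchanged.
\end{theorem}

\begin{corollary}
Conjecture~1 of~\cite{BL} holds for linear data structures, with $d=2$ and $\eps=(\sqrt2-1)/3>0.138$. In $\Real^d$, every linear data structure for the grid problem with $t_u=n^{o(1)}$ has $t_q\ge n^{1-2/(d+1)-o(1)}$.
\end{corollary}

Storing just the weights gives $t_u=1$ and $t_q=\Delta$ for the hyperplanes. So when updates are fast, no linear data structure is polynomially faster than reading the points in the range one by one. By the Szemer\'edi--Trotter theorem~\cite{ST}, this naive solution has average query time $O(n^{1/3})$ for \emph{any} $n$ points and $\Theta(n)$ lines in the plane. The exponent $1/3$ is therefore optimal for line queries.

Next, we bound the size of circuits that answer all queries at once.

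\begin{theorem}\label{thm:circuit}
For every $D\ge2$ and every field, a linear circuit of depth $D$ for the incidence matrix of the grid problem has $\Omega(n\Delta^{\gamma_D})$ wires, where
\[
\gamma_D=\frac{\sqrt{(D-1)^2+1}-(D-1)}{D}\ge\frac1{2D^2}.
\]
\end{theorem}

For points and lines in the plane and $D=2$, this is $\Omega(n^{1.069})$ wires.

We also treat cell probe data structures in which only one of the two algorithms is restricted. Here the weights are bits, an update flips one of them, cells have $w$ bits, and $t_u,t_q$ are worst-case bounds. Following~\cite{BL}, updates are \emph{memoryless} if each update probes a fixed set of cells and changes each of them by a function of that cell's old contents alone. They are \emph{history independent} if the memory is a function of the current weights. A randomized data structure must have these properties for each fixing of its random bits.

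\begin{theorem}\label{thm:onesided}
Consider a cell probe data structure for the grid problem over $\GF(2)$.
\begin{enumerate}
\item[(a)] Suppose the updates are memoryless and history independent. The query algorithm may be arbitrary, and each query may err with probability $1/3$. Then Theorem~\ref{thm:ds} holds with $wt_u\lceil2\lg n\rceil$ and $wt_q$ in place of $t_u$ and $t_q$.
\item[(b)] Suppose the data structure is deterministic, and each query probes a fixed set of cells and returns a fixed $\GF(2)$-polynomial of degree at most $r$ in their bits. The update algorithm may be arbitrary. Then Theorem~\ref{thm:ds} holds with $(wt_u)^r$ and $(wt_q)^r$ in place of $t_u$ and $t_q$.
\end{enumerate}
\end{theorem}

All three theorems follow from one inequality. For $\alpha,\beta\in(0,1)$, define
\[
E(\alpha,\beta)=\frac{\alpha+\beta}2+\sqrt{\Big(1-\frac{\alpha+\beta}2\Big)^2+\alpha\beta}.
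\]
This number lies between $1$ and $2$.

\begin{theorem}\label{thm:main}
Let $M$ be the incidence matrix of the grid problem. Over any field and for all $\alpha,\beta\in(0,1)$, every decomposition~\eqref{eq:dec} satisfies
\[
\sum_i|U_i|^\alpha|V_i|^\beta\ge\frac n\kappa\,\Delta^{E(\alpha,\beta)-1}.
\]
\end{theorem}

There is an obvious way to apply the known circuit bounds to the grid. A weighted sum of $m$ parallel hyperplane queries is a Fourier coefficient, so the grid computes a character table of order $\Delta$. This reduction loses a factor $m$. It gives a weaker polynomial bound on $t_ut_q$ for $d\ge6$ and nothing for $d\le5$. Our main new step, Lemma~\ref{lem:transfer}, removes the loss: every spectral point values the grid at least as highly as $\Omega(m)$ independent character tables.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:lower} and derive the other theorems in Section~\ref{sec:apps}.

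\section{Lower Bounds}\label{sec:lower}
A decomposition remains valid over any extension field, so throughout this section $\F$ is algebraically closed. As in~\cite{Companion,Tomar}, we associate with a matrix $M$ the four-party tensor
\[
T_M=\sum_{r,c}M_{r,c}\,\ket{r}\ket{r}\ket{c}\ket{c}.
\]
The map $M\mapsto T_M$ is linear. For a rank-one matrix we have
\begin{equation}\label{eq:rankone}
T_{UV^T}\le\unit{|U|}_{\{1,2\}}\otimes\unit{|V|}_{\{3,4\}}.
\end{equation}
Our goal is a spectral point that is small on these two links and large on the grid.

\subsection{From Incidences to Character Tables}
We start with a standard interpolation argument; see Bini~\cite{Bini} and Christandl et al.~\cite{CHNVZ}.

\begin{lemma}\label{lem:interp}
Let $\Phi$ be a spectral point, and let $T(\lambda)$ be a tensor whose entries are polynomials in $\lambda$. If $\Phi(T(\lambda))\le c$ for infinitely many $\lambda\in\F$, then the same holds for all $\lambda\in\F$.
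\end{lemma}
\begin{proof}
Let $e$ bound the degrees, and fix $\lambda_0\in\F$. By Lagrange interpolation, $T(\lambda_0)^{\otimes K}$ is a linear combination of $eK+1$ tensors $T(\lambda)^{\otimes K}$ with $\Phi(T(\lambda))\le c$. Hence $\Phi(T(\lambda_0))^K\le(eK+1)c^K$. Take $K$th roots and let $K\to\infty$.
\end{proof}

The next lemma applies to the vertical translates of any family of integer-valued graphs. The quadratic weights in its proof are the device of Behrend~\cite{Behrend} and Strassen~\cite{Strassen87}.

\begin{lemma}\label{lem:transfer}
Let $m$ be a positive integer that is non-zero in $\F$. Let $\mathcal A,\mathcal X$ be finite sets and let $\varphi:\mathcal A\times\mathcal X\to\{0,\dots,m\}$. Let $M$ have rows $(a,b)\in\mathcal A\times[m]$ and columns $(x,y)\in\mathcal X\times[2m]$, with entry $1$ if $y=\varphi(a,x)+b$ and $0$ otherwise. For $z\in\F$, let $H(z)$ be the $\mathcal A\times\mathcal X$ matrix with entries $z^{\varphi(a,x)}$. Then for every spectral point $\Phi$ on four parties and every $\omega\in\F$,
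\[
\Phi(T_M)\ge\frac m3\,\Phi(T_{H(\omega)}).
\]
\end{lemma}
\begin{proof}
Let $\zeta\in\F$ be a primitive $m$th root of unity. Let $s=\lceil m/3\rceil$, so that $3(s-1)<m$. For non-zero $\tau,\lambda\in\F$, apply the following maps to $T_M$, where every sum is over $i\in[s]$:
\begin{align*}
\text{party 1:}\quad\ket{a,b}&\mapsto m^{-1}\tau^{-b}\sum_i\lambda^{-3i^2}\zeta^{-3ib}\ket{a,i},\\
\text{party 2:}\quad\ket{a,b}&\mapsto\sum_i\lambda^{i^2}\zeta^{ib}\ket{a,i},\\
\text{party 3:}\quad\ket{x,y}&\mapsto\tau^{y}\sum_i\lambda^{i^2}\zeta^{iy}\ket{x,i},\\
\text{party 4:}\quad\ket{x,y}&\mapsto\sum_i\lambda^{i^2}\zeta^{iy}\ket{x,i}.
\end{align*}
Call the result $S_\tau(\lambda)$. Parties 1 and 2 still share the label $a$, and parties 3 and 4 still share $x$. Substituting $y=\varphi(a,x)+b$, the coefficient of $\ket{a,i_1}\ket{a,i_2}\ket{x,i_3}\ket{x,i_4}$ is
\[
\lambda^{i_2^2+i_3^2+i_4^2-3i_1^2}\cdot\big(\tau\zeta^{i_3+i_4}\big)^{\varphi(a,x)}\cdot\frac1m\sum_{b\in[m]}\zeta^{(i_2+i_3+i_4-3i_1)b}.
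\]
Since $|i_2+i_3+i_4-3i_1|<m$, the last factor is $1$ if $i_2+i_3+i_4=3i_1$ and $0$ otherwise. In the first case the exponent of $\lambda$ equals
\[
(i_2-i_1)^2+(i_3-i_1)^2+(i_4-i_1)^2 .
\]
Thus the entries of $S_\tau(\lambda)$ are polynomials in $\lambda$, and at $\lambda=0$ only the terms with $i_1=i_2=i_3=i_4$ remain:
\[
S_\tau(0)=\bigoplus_{i\in[s]}T_{H(\tau\zeta^{2i})}.
\]
We have $S_\tau(\lambda)\le T_M$ for all $\lambda\ne0$. Lemma~\ref{lem:interp} and additivity therefore give
\begin{equation}\label{eq:sum}
\Phi(T_M)\ge\sum_{i\in[s]}\Phi\big(T_{H(\tau\zeta^{2i})}\big)\qquad\text{for every }\tau\ne0.
\end{equation}

It remains to choose $\tau$. Let $c<\Phi(T_{H(\omega)})$. By Lemma~\ref{lem:interp} again, only finitely many $z$ satisfy $\Phi(T_{H(z)})\le c$. The field is infinite, so there is a $\tau\ne0$ for which none of the $s$ values $\tau\zeta^{2i}$ is such a $z$. Then~\eqref{eq:sum} gives $\Phi(T_M)\ge sc$. Let $c$ increase to $\Phi(T_{H(\omega)})$.
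\end{proof}

For a finite abelian group $G$, define the \emph{addition tensor}
\[
X_G=\sum_{u,x\in G}\ket{u}\ket{u+x}\ket{x}\ket{x}.
\]
Suppose $G=(\Z/\ell\Z)^{d-1}$, where $\ell$ is non-zero in $\F$. Let $\omega$ be a primitive $\ell$th root of unity and let $H=(\omega^{a\cdot x})_{a,x\in G}$. Then
\begin{equation}\label{eq:fourier}
X_G\le T_H.
\end{equation}
To see this, apply $\ket a\mapsto|G|^{-1}\sum_u\omega^{a\cdot u}\ket u$ at party 1 and $\ket a\mapsto\sum_{v}\omega^{-a\cdot v}\ket{v}$ at party 2. The sum over $a$ leaves exactly the terms with $v=u+x$.

\subsection{The Value of the Addition Tensor}
The next lemma is the only place where we use the Flat Theorem. For $\alpha=\beta$ the value in the lemma is known from~\cite{Companion}, and Ye~\cite{Ye} has bounds of this kind for $\alpha\neq\beta$. We give a direct proof, so that nothing beyond the statement in Section~\ref{sec:flat} is needed.

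\begin{lemma}\label{lem:value}
Let $G$ be an abelian group of order $N$, let $\alpha,\beta\in(0,1)$ and let $\eta>0$. There is a spectral point $\Psi$ on four parties such that for all $q\ge1$,
\[
\Psi(\unit q_{\{1,2\}})=q^\alpha,\qquad
\Psi(\unit q_{\{3,4\}})=q^\beta,\qquad
\Psi(X_G)\ge N^{E(\alpha,\beta)-\eta}.
\]
\end{lemma}

We prove this with a network code. Think of $X_G$ as a channel that can be used once: party 1 enters $u$, party 3 enters $x$, party 2 receives $u+x$ and party 4 receives $x$. A link of size $N$ is likewise a channel for one element of $G$. We tile part of the plane with copies of $X_G$ and send many messages across it. Superposing three flows on a lattice is a familiar idea in network coding; see for instance~\cite{EHK}.

\paragraph{The Network.}
Let $\sigma=(\alpha+\beta)/2$ and $h=\sqrt{(1-\alpha)(1-\beta)}$. Then
\[
E(\alpha,\beta)=\sigma+\sqrt{\sigma^2+h^2}.
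\]
Let $L$ be a large even integer and let $J=L^2+L+4$. For each row $j$ with $|j|\le J$ and each column $i$ with $0\le i\le L$, draw a horizontal segment centred at $(i\sigma,jh)$. If $i+j$ is even, the segment is \emph{even} and has length $\beta$. Otherwise it is \emph{odd} and has length $\alpha$. Consecutive segments in a row share an endpoint. The set $W$ of parties consists of all endpoints.

Two segments in the same column and in adjacent rows span a trapezoid, which we call a \emph{tile}. There are $2J(L+1)=2L^3+O(L^2)$ tiles. The legs of a tile have length $\sqrt{h^2+(\beta-\alpha)^2/4}=1-\sigma$, so its set $Q$ of corners has $\mu(Q)=1$.

On each tile $Q$ we place a copy $X_Q$ of $X_G$. Parties 1 and 2 are the left and right ends of the odd segment. Parties 3 and 4 are the left and right ends of the even segment. We also use $O(L^2)$ auxiliary links of size $N$ and length $O(1)$, along the left and right boundaries.

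\paragraph{Encoding Procedure.}
The messages are elements $A_s,B_s\in G$ for even $s$ with $|s|\le L^2$, and $C_s\in G$ for all $s$ with $|s|\le L^2$. Symbols with indices outside these ranges are $0$. Message $A_s$ starts at the left end of row $-s$, while $B_s$ and $C_s$ start at the left end of row $s$.

For $i+j$ even, define the \emph{state} $(f_{j,i},g_{j,i})$ by
\begin{align*}
f_{j,i}&=A_{i-j}+B_{i+j}+C_j,\\
g_{j,i}&=2A_{i-j}-A_{i-j-2}+B_{i+j}+C_{j-1}.
\end{align*}
For $i+j$ odd, the states satisfy
\begin{align}
2f_{j,i+1}-g_{j,i+1}&=(f_{j,i-1}-g_{j,i-1})+g_{j+1,i},\label{eq:up}\\
g_{j,i+1}-f_{j,i+1}&=-f_{j,i-1}+f_{j-1,i}.\label{eq:down}
\end{align}
Indeed, both sides of~\eqref{eq:up} equal $A_{i-j-1}+B_{i+j+1}+2C_j-C_{j-1}$, and both sides of~\eqref{eq:down} equal $A_{i-j+1}-A_{i-j-1}+C_{j-1}-C_j$.

The protocol has rounds $i=0,\dots,L$ and keeps the following invariant. Before round $i$, the left end of the segment in row $j$ and column $i$ knows $(f_{j,i},g_{j,i})$ if the segment is even, and $(f_{j,i-1},g_{j,i-1})$ if it is odd.

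For $i=0$, the required state involves only messages that start within three rows of row $j$. We deliver these by auxiliary links. In the rows $j=\pm J$, all states with $-1\le i\le L+1$ are zero, so there the invariant always holds.

Round $i$ uses the tiles in column $i$.
\begin{itemize}
\item The left end of an even segment in row $j$ enters $f_{j,i}$ into the tile above it and $g_{j,i}$ into the tile below it. The right end receives both values.
\item The left end of an odd segment in row $j$ enters $f_{j,i-1}-g_{j,i-1}$ into the tile above it and $-f_{j,i-1}$ into the tile below it. The right end receives the right-hand sides of~\eqref{eq:up} and~\eqref{eq:down}. Their sum is $f_{j,i+1}$, and then~\eqref{eq:down} gives $g_{j,i+1}$.
\end{itemize}
Segments in the rows $\pm J$ skip the missing tile. This establishes the invariant for the next round.

\paragraph{Decoding Procedure.}
After round $L$, the right end of row $j$ knows $(f_{j,L},g_{j,L})$ if $j$ is even, and $(f_{j,L+1},g_{j,L+1})$ if $j$ is odd. We sweep up the right boundary through the even rows $j=-J+2,\dots,J-2$.

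When the sweep reaches row $j$, it carries $A_{L-j+2}$, $A_{L-j}$ and $B_{L+j}$. At the start all three are zero. The right end of row $j$ obtains the states of the rows $j\pm1$ by auxiliary links. It then computes and outputs
\begin{align*}
C_j&=f_{j,L}-A_{L-j}-B_{L+j},\\
C_{j-1}&=f_{j-1,L+1}-A_{L-j+2}-B_{L+j},\\
A_{L-j-2}&=2A_{L-j}+B_{L+j}+C_{j-1}-g_{j,L},\\
B_{L+j+2}&=g_{j+1,L+1}-2A_{L-j}+A_{L-j-2}-C_j,
\end{align*}
omitting from its output the symbols that are not messages. Finally it passes $A_{L-j}$, $A_{L-j-2}$ and $B_{L+j+2}$ to row $j+2$ by auxiliary links. In this way every message is output exactly once.

\paragraph{Analysis.}
Let $Y$ be the product of all the tensors $X_Q$ and all auxiliary links. Let $Y'$ be the product, over all messages, of a link of size $N$ between the party where the message starts and the party that outputs it. We claim that $Y'\le Y$.

The tensor $Y$ is the sum of all assignments of values to channel ends that obey the channels. A basis vector of one party lists the values which that party enters and receives. Map this vector to the sum of $\ket{\text{own messages},\text{outputs}}$ over those choices of the party's own messages for which the entered values follow the protocol, given the received values. Each entered value depends only on the party's messages and on values received earlier. So for every choice of all messages, exactly one assignment survives at all parties, namely the execution of the protocol. Its outputs are correct, and hence the image of $Y$ is $Y'$.

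Let $\Phi$ be the spectral point that the Flat Theorem gives for $W$, and put $\Psi=\Phi^{\mu(W)}$. Then $\Psi$ is monotone and multiplicative, and $\Psi(\unit q_A)=q^{\mu(A)}$ for all non-empty $A\subseteq W$.

Each of the $2L^2+2$ messages $A_s,B_s$ moves $L\pm O(1)$ columns and $L\pm O(1)$ rows, which is a distance of at least $L\sqrt{\sigma^2+h^2}-O(1)$. Each of the $2L^2+1$ messages $C_s$ moves a distance of at least $L\sigma$. The auxiliary links have total length $O(L^2)$. Therefore $\Psi(Y')\le\Psi(Y)$ gives
\[
\prod_Q\Psi(X_Q)\ge N^{2L^3E(\alpha,\beta)-O(L^2)}.
\]
There are $2L^3+O(L^2)$ tiles. So if $L$ is large enough, some tile $Q$ has $\Psi(X_Q)\ge N^{E(\alpha,\beta)-\eta}$.

Restrict $\Psi$ to tensors on the four corners of this tile. The two links in the lemma have the required values, and it remains to check additivity. Let $S,T$ be tensors on $Q$. After relabelling bases, $(S\oplus T)^{\otimes K}$ is the direct sum on $Q$ of the $K+1$ tensors
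\[
R_r=\Big\langle\tbinom Kr\Big\rangle_Q\otimes S^{\otimes r}\otimes T^{\otimes(K-r)},\qquad 0\le r\le K.
\]
Since $\mu(Q)=1$, we have $\Psi(R_r)=\binom Kr\Psi(S)^r\Psi(T)^{K-r}$. Monotonicity and the subadditivity of $\Phi$ give
\[
\max_r\Psi(R_r)\le\Psi(S\oplus T)^K\le(K+1)^{\mu(W)}\max_r\Psi(R_r).
\]
The maximum is within a factor $K+1$ of $(\Psi(S)+\Psi(T))^K$. Taking $K$th roots and letting $K\to\infty$ shows that $\Psi(S\oplus T)=\Psi(S)+\Psi(T)$. This proves Lemma~\ref{lem:value}.\qed

\subsection{The Grid}
\begin{restated}[Restatement of Theorem~\ref{thm:main}]
For all $\alpha,\beta\in(0,1)$, every decomposition $M=\sum_iU_iV_i^T$ of the incidence matrix of the grid problem has $\sum_i|U_i|^\alpha|V_i|^\beta\ge(n/\kappa)\Delta^{E(\alpha,\beta)-1}$.
\end{restated}
\begin{proof}
Write $E=E(\alpha,\beta)$, and consider the hyperplanes first. Of two consecutive integers, at least one is non-zero in $\F$. Choose $k'\in\{k-1,k\}$ and $m'\in\{m-1,m\}$ that are non-zero in $\F$.

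Let $M'$ be the submatrix of $M$ with $a,x\in[k']^{d-1}$, $b\in[m']$ and $y\in[2m']$. Since $a\cdot x\le(d-1)(k-1)^2\le m'$, this is the matrix of Lemma~\ref{lem:transfer} for $m'$ and $\varphi(a,x)=a\cdot x$. Let $\omega$ be a primitive $k'$th root of unity. Let $G=(\Z/k'\Z)^{d-1}$, which has order $N\ge\Delta/2^{d-1}$.

For $\eta>0$, take $\Psi$ from Lemma~\ref{lem:value}. Then
\[
\sum_i|U_i|^\alpha|V_i|^\beta\ \ge\ \Psi(T_M)\ \ge\ \Psi(T_{M'})\ \ge\ \frac{m'}3\Psi(T_{H(\omega)})\ \ge\ \frac{m'}3N^{E-\eta}.
\]
The first step uses~\eqref{eq:rankone} and subadditivity, and the second uses monotonicity. The third is Lemma~\ref{lem:transfer}, and the last uses~\eqref{eq:fourier}.

Let $\eta\to0$. Since $m'\ge m/2$, $E\le2$ and $m\Delta=n/2$, we obtain
\[
\sum_i|U_i|^\alpha|V_i|^\beta\ge\frac{n\Delta^{E-1}}{12\cdot4^{d-1}}=\frac{2n}\kappa\Delta^{E-1}.
\]

Now consider the halfspaces. The row of hyperplane $(a,b)$ is the row of halfspace $(a,b+1)$ minus the row of halfspace $(a,b)$. Each halfspace is used at most twice in this way. A decomposition for the halfspaces thus gives one for the hyperplanes in which every $V_i$ is unchanged and every $|U_i|$ is at most doubled. This costs at most a factor $2$.
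\end{proof}

\section{Circuits and Data Structures}\label{sec:apps}
We now derive the remaining theorems. The first two come from different choices of $\alpha$ and $\beta$.

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Take $\beta=1-\alpha$. By H\"older's inequality and $|\Ran|\le n$,
\[
\sum_i|U_i|^\alpha|V_i|^{1-\alpha}\le\Big(\sum_i|U_i|\Big)^\alpha\Big(\sum_i|V_i|\Big)^{1-\alpha}\le n\,t_q^\alpha\,t_u^{1-\alpha}.
\]
Theorem~\ref{thm:main} therefore gives, for every $\alpha\in(0,1)$,
\begin{equation}\label{eq:tradeoff}
\kappa\,t_q^\alpha\,t_u^{1-\alpha}\ge\Delta^{\sqrt{1/4+\alpha(1-\alpha)}-1/2}.
\end{equation}
The bound on $t_ut_q$ is the case $\alpha=1/2$.

For the second bound, let $v=\alpha(1-\alpha)$. We have $(1/2+v-v^2)^2=1/4+v-2v^3+v^4\le1/4+v$. So the exponent in~\eqref{eq:tradeoff} is at least $v-v^2\ge\alpha-2\alpha^2$. Taking logarithms and dividing by $\alpha$ gives
\[
\lg t_q\ge\lg\Delta-2\alpha\lg\Delta-\frac{\lg(\kappa t_u)}\alpha.
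\]
Set $\alpha=\sqrt{\lg(\kappa t_u)/(2\lg\Delta)}$. If $\alpha<1$, this is the claimed bound. If $\alpha\ge1$, the claimed bound is below $1$ and holds trivially. Finally,~\eqref{eq:tradeoff} is unchanged when we exchange $t_u$ with $t_q$ and $\alpha$ with $1-\alpha$.
\end{proof}

A \emph{linear circuit} is a directed acyclic graph whose sources are the inputs and whose sinks are the outputs. Every wire has a coefficient in $\F$, and every non-input node computes the corresponding linear combination of its predecessors. The depth is the length of the longest path. The following proof is a variant of the grouping of paths by degrees in~\cite{Tomar}.

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Consider a circuit of depth $D$ with $s$ wires. An entry of $M$ is a sum over the paths from an input to an output, where each path contributes the product of its coefficients. Order the nodes by total degree, breaking ties arbitrarily, and assign each path to its highest node.

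A path assigned to $v$ consists of a path from an input to $v$ and a path from $v$ to an output, both of which use only lower nodes apart from $v$. The two parts can be chosen independently. So the paths assigned to $v$ contribute a rank-one matrix $U_vV_v^T$.

Let $r$ and $r'$ be the lengths of the longest paths into and out of $v$, so that $r+r'\le D$. All nodes on the paths assigned to $v$ have degree at most $\deg(v)$. Hence $|V_v|\le\deg(v)^r$ and $|U_v|\le\deg(v)^{r'}$. It follows that
\[
\sum_v\big(|U_v|\,|V_v|\big)^{1/D}\le\sum_v\deg(v)=2s.
\]
Apply Theorem~\ref{thm:main} with $\alpha=\beta=1/D$. The resulting exponent is
\[
E(1/D,1/D)-1=\gamma_D=\frac1{D\big(\sqrt{(D-1)^2+1}+D-1\big)}\ge\frac1{2D^2}.\qedhere
\]
\end{proof}

For the last theorem, we turn the given data structure into a linear one. Both conversions use standard ideas: the first comes from linear sketching, and the second evaluates the data structure on unit vectors, as in~\cite{Jukna}.

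\begin{proof}[Proof of Theorem~\ref{thm:onesided}]
(a) Fix all random bits. Let $F_c(x)$ be the contents of cell $c$ when the weight vector is $x\in\GF(2)^n$. Since updates are memoryless, $F_c(x)=F_c(x')$ implies $F_c(x+e_j)=F_c(x'+e_j)$ for every unit vector $e_j$. The level sets of $F_c$ are therefore the cosets of a subspace. This subspace has codimension at most $w$, and it contains $e_j$ whenever update $j$ does not probe $c$. So knowing the cell is equivalent to knowing at most $w$ linear forms, which involve only weights whose updates probe $c$.

Now fix a query and let $x$ be uniform. Given the cells that the query probes and their contents, $x$ is uniform on the affine subspace determined by the forms of these cells. If the query's row of $M$ is not in the span of these forms, the answer is correct with conditional probability exactly $1/2$. The overall success probability is at least $2/3$. So with probability at least $1/3$ over the random bits, the row is spanned by the forms of at most $t_q$ cells.

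Make $\lceil2\lg n\rceil$ independent choices of the random bits. Since $n(2/3)^{2\lg n}<1$, there is an outcome in which every row is spanned in this way for at least one choice. Store the forms of all these choices. This is a linear data structure with update time at most $wt_u\lceil2\lg n\rceil$ and query time at most $wt_q$.

(b) Let $y$ be the bit vector of a memory state in which all weights are zero. Let $y+z_j$ be the state after flipping weight $j$, so that $|z_j|\le wt_u$. The answer to query $i$ on the state $y+z$ is a multilinear polynomial $\sum_Sc_{i,S}\prod_{b\in S}z(b)$. It has degree at most $r$ and involves at most $wt_q$ bits of $z$. Its constant term is zero, since the answer on $y$ is zero. Hence
\[
M_{i,j}=\sum_{1\le|S|\le r}c_{i,S}\prod_{b\in S}z_j(b).
\]
This is a decomposition~\eqref{eq:dec} with one term for each set $S$. Every row takes part in at most $(wt_q)^r$ terms, and every column in at most $(wt_u)^r$ terms.
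\end{proof}

\section{Conclusion}
Using the Flat Theorem, we have shown that halfplane range searching is polynomially hard for linear data structures over every field. This gives the linear case of the conjecture of Brody and Larsen, together with the circuit lower bound they were aiming for.

Two gaps remain. For halfspaces and fast updates, the true query exponent lies between $1-2/(d+1)$ and $1-1/d$. In the plane, the Szemer\'edi--Trotter theorem shows that line queries alone cannot close this gap. More importantly, every one of our bounds needs algebraic structure in the updates or in the queries. We obtain nothing when both algorithms are arbitrary, and a polynomial lower bound in the unrestricted cell probe model is still open.

\end{document}
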